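\documentclass[11pt,notitlepage]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newenvironment{pf}{\noindent{\bf Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of #1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\n}{\nabla}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

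\begin{document}

\title{\bf Nirenberg problem on high dimensional spheres:\\ Undecidability for polynomial curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We prove that, in every sufficiently large odd dimension, no algorithm decides whether a positive polynomial with rational coefficients is the scalar curvature of a metric conformal to the round metric of the sphere. This remains true for polynomials of bounded degree which are arbitrarily close to a constant. More precisely, every recursively enumerable set of positive integers is the set of solvable members of a one-parameter polynomial family. The proof rests on a blow up analysis without energy bound. It shows that the numbers of bubbles of any solution satisfy a prescribed Diophantine equation. Conversely, we construct infinitely many solutions from each integer root of that equation.

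\section{Introduction and main results}

Let $K$ be a smooth positive function on the round sphere $(\Sn,g_0)\subset\R^{n+1}$, $n\ge3$. Nirenberg's question is whether $K$ is the scalar curvature of a metric conformal to $g_0$. Up to a constant factor, this is the equation
$$
(\mathcal N_K)\qquad -\Delta_{g_0}u+\frac{n(n-2)}4\,u=Ku^{p},\quad u>0\quad\mbox{on }\Sn,\qquad p:=\frac{n+2}{n-2}.
$$
Kazdan and Warner \cite{KW} found that every solution satisfies
\begin{equation}\label{KW}
\int_{\Sn}(\cX K)\,u^{p+1}=0\qquad\mbox{for every conformal vector field }\cX .
\end{equation}
Hence some functions are excluded, and it is known that conditions of this type do not suffice for solvability \cite{HL}. Much of the subsequent work has looked for criteria that can be read off from $K$. They include index counting formulae on $\mathbb S^3$ and $\mathbb S^4$ \cite{BC,BCCH,CGY,L2,SZ} and, in higher dimensions, conditions of flatness \cite{L1}, of closeness to a constant \cite{CY} and of pinching \cite{MM2}.

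The solutions are the positive critical points of
$$
I_K(u):=\frac12\|u\|^2-\frac1{p+1}\int_{\Sn}K|u|^{p+1},\qquad \|u\|^2:=\int_{\Sn}|\n u|^2+\frac{n(n-2)}4u^2 .
$$
This functional loses compactness through rescaled copies of the \emph{bubble}
$$
U(y):=c_0(1+|y|^2)^{-\g},\qquad \g:=\frac{n-2}2,\qquad c_0:=(n(n-2))^{\g/2}.
$$
Up to translations and dilations, $U$ is the only positive solution of $-\Delta U=U^p$ in $\R^n$ \cite{CGS}. For Morse functions $K$ with $\Delta K\neq0$ at the critical points, bounded energy blow up of the subcritical approximation has been described by Malchiodi and Mayer \cite{MM1} when the weak limit is zero, and by Ahmedou, Ben Ayed and El Mehdi \cite{ABE1} when it is not. These descriptions yield existence and multiplicity results \cite{MM2,ABE2}. In high dimensions, however, the energy need not be bounded, as Chen and Lin \cite{CL1} and Wei and Yan \cite{WY} have shown.

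We prove that, because of solutions of large energy, the solvability of $(\mathcal N_K)$ has no effective characterization.

\begin{thm}\label{T1}
There is $n_0$ such that, for every odd $n\ge n_0$, there is an integer $D$ with the following property. No algorithm decides, given a polynomial $K\in\mathbb Q[x_1,\dots,x_{n+1}]$ of degree at most $D$ which is positive on $\Sn$, whether $(\mathcal N_K)$ has a solution.
\end{thm}

This follows from the next statement, applied to a recursively enumerable set which is not recursive.

\begin{thm}\label{T2}
Let $n\ge n_0$ be odd, let $\ell\in\mathbb N$ and $0<\delta<1$, and let $A$ be a recursively enumerable set of positive integers. There is a polynomial $K_s(x)$ with rational coefficients, of degree at most $2$ in $s$ and at most $D(n)$ in $x$, such that $\|K_s-1\|_{C^\ell(\Sn)}<\delta$ for $0\le s\le1$ and, for every positive integer $\alpha$:
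\begin{enumerate}
\item[i)] if $\alpha\notin A$, then $(\mathcal N_{K_{1/\alpha}})$ has no solution;
\item[ii)] if $\alpha\in A$, then $(\mathcal N_{K_{1/\alpha}})$ has a sequence of solutions with $\|u\|\to\infty$.
\end{enumerate}
If $A$ is not recursive, then the least value of $\|u\|$ among the solutions is not bounded by any computable function of $\alpha\in A$.
\end{thm}

For a rational polynomial, one can compute the critical set, the Morse indices, the signs of $\Delta K$ and the pinching constant. So no computable condition on such data is both necessary and sufficient for solvability. The functions $K_s$ are not Morse functions. We do not treat Morse functions, even dimensions or low dimensions.

Let us describe the proof. We perturb a function which increases along a conformal vector field. Its critical set consists of two poles, a sphere $\Sigma$ and circles $C_0,\dots,C_r$. The orders of flatness force every solution to have exactly one bubble near $\Sigma$ and some number $k_l$ of much smaller bubbles near each $C_l$. The small bubbles attract the large one, so that its position records the integers $k_l-k_0$. The identity \eqref{KW} then evaluates the perturbation at that position. We choose the perturbation so that \eqref{KW} can hold only when these integers solve a given Diophantine equation. The link with $A$ is the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. Applied to a universal recursively enumerable set, it gives the following.

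\medskip
\noindent{\bf (D)} \emph{There are absolute constants $r,d$ such that, for every recursively enumerable set $A$, there is a polynomial $P\in\mathbb Z[b_2,\dots,b_r]$ of degree at most $d$ for which $\alpha\in A$ if and only if $P(\alpha,b_3,\dots,b_r)=0$ has a solution in integers.}

\medskip
Several of the tools come from earlier work. Balancing conditions for the parameters of the bubbles go back to Bahri \cite{B} and are the method of \cite{ABE1}. Our treatment of isolated blow up points follows Schoen and Zhang \cite{SZ}, Li \cite{L1}, and Chen and Lin \cite{CL2}. Rings of bubbles, and weighted norms which are uniform in their number, come from \cite{WY,LWX}. Ji and Pu \cite{JP} recently combined \eqref{KW} with flatness along a critical manifold to obtain compactness. Hilbert's tenth problem has been used to prove undecidability for general classes of differential equations \cite{Ad,DL}. Here the operator and the nonlinearity are fixed, and only the curvature varies.

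Section 2 contains a finite dimensional reduction for an unbounded number of bubbles. In Section 3 we define $K_s$ and expand the balancing conditions. Section 4 analyzes an arbitrary solution and proves part i) of Theorem \ref{T2}, and Section 5 proves part ii). Two auxiliary lemmas are proved in the appendix.

\section{Finite dimensional reduction}

In a stereographic chart, $(\mathcal N_K)$ reads $u=\Gamma(Ku^p)$ in $\R^n$, where $\Gamma:=(-\Delta)^{-1}$. Given $N\ge1$ centres $a_j\in\R^n$ and scales $t_j>0$, we set
$$
m_j:=K(a_j)^{-\g/2}t_j^\g,\qquad \delta_j(x):=\frac{c_0m_j}{(t_j^2+|x-a_j|^2)^{\g}},\qquad W:=\sum_j\delta_j,\qquad y_j:=\frac{x-a_j}{t_j},
$$
$$
H_j(x):=\sum_{i\ne j}m_i|x-a_i|^{2-n},\qquad h_j:=H_j(a_j),\qquad t:=\min_jt_j .
$$
Thus $-\Delta\delta_j=K(a_j)\delta_j^p$. We write $\jp y:=(1+|y|^2)^{1/2}$ and $S_n:=\int_{\R^n}U^{p+1}$.

All asymptotic statements refer to sequences with $t\to0$, whose index is omitted. Along a sequence $N$ may be unbounded, and $K$ may vary in a bounded subset of $C^\infty(\Sn)$ with a positive lower bound. The symbols $o$, $O$, $\ls$ and $\asymp$ are uniform in $j$, and their constants may depend on $n$. We write
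$$
a\la b,\quad\mbox{or}\quad a=O^*(b),\qquad\mbox{if}\quad |a|\ls t^{-C/n}\,b\quad\mbox{with $C$ \emph{independent of $n$}.}
$$
Only finitely many such $C$ occur. We take $n_0$ much larger than all of them, and than $r$ and $d$.

A sequence of configurations is \emph{admissible} if the centres are bounded and
\begin{equation}\label{adm}
\sum_jm_j\ls t^{\g-1},\qquad |a_i-a_j|\gtrsim t^{1/(n-2)}\quad(i\ne j),\qquad |\n K(a_j)|\ls t_j .
\end{equation}
Then $N\ls1/t$, $t_j\la t$, $m_i\ls m_j/t$ and $h_j\ls t^{\g-2}$. Fix a small constant $\rho_*>0$ and let $B_j:=B(a_j,\rho_j)$, where
$$
\rho_j:=\min\Big\{\rho_*,\ \tfrac14\min_{i\ne j}|a_i-a_j|,\ (m_j/h_j)^{1/(n-2)}\Big\}.
$$
It follows that
\begin{equation}\label{rho}
\rho_j^{-1}\la1,\qquad m_j\rho_j^{2-n}\ls m_j+\frac{h_j}t,\qquad 0\le\frac{W-\delta_j}{\delta_j}\ls\Big(\frac{t_j\jp{y_j}}{\rho_j}\Big)^{n-2}\ls1\quad\mbox{in }2B_j.
\end{equation}
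We use the norms
$$
\|\phi\|_W:=\sup\frac{|\phi|}W,\qquad \|f\|_*:=\sup\frac{|f|}\Omega,\qquad\mbox{where }\ \Omega:=\sum_j\delta_j^p\jp{y_j}^{2-1/n}.
$$
Since $\Gamma(\jp y^{-n-1/n})\ls U$, we have $\|\Gamma f\|_W\ls\|f\|_*$. From \eqref{rho} and $W^p\le N^{p-1}\sum\delta_j^p$ we get
\begin{equation}\label{Wp}
W^p\ls\jp{y_j}^{-1}\Omega\quad\mbox{in }B_j,\qquad W^p\la t^2\,\Omega\quad\mbox{outside }\bigcup_j B_j .
\end{equation}
In $B_j$ we have $|K-K(a_j)|\ls(t_j\jp{y_j})^2$. Together with \eqref{rho} and \eqref{Wp}, this gives
\begin{equation}\label{res}
\|KW^p+\Delta W\|_*\la t^2 .
\end{equation}
We also record a tail estimate. If $\psi$ is bounded and $|\psi(x)|\ls t_j^n+|x-a_j|^{n+1}$ for every $j$, then $\int|\psi|\delta_j^{p+1}\ls m_j^{p+1}$. Minkowski's inequality yields
\begin{equation}\label{tail}
\int_{\R^n}|\psi|\,W^{p+1}\ls\Big(\sum_jm_j\Big)^{p+1}.
\end{equation}

The solutions of $-\Delta Z=pU^{p-1}Z$ with $|Z|\ls U$ are spanned by $Z_0:=\g U+y\cdot\n U$ and $Z_k:=\partial_kU$, $1\le k\le n$; see \cite{BE}. Choose $\chi_0,\dots,\chi_n\in C_c^\infty(B(0,1))$ with $\int\chi_kU^pZ_{k'}=\delta_{kk'}$. We take $\chi_0$ radial and, for $k\ge1$, $\chi_k$ equal to the $k$-th coordinate times a fixed radial function. For $\fc=(\fc_{jk})$ put
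$$
\widetilde K:=K+\sum_{j,k}\fc_{jk}\,\chi_k(y_j),\qquad |\fc|:=\max|\fc_{jk}| .
$$

\begin{lem}\label{lin}
If $\|\phi\|_W<\infty$ and $\phi=\Gamma\big(pKW^{p-1}\phi+(\widetilde K-K)W^p+f\big)$, then
$$
\|\phi\|_W+|\fc|\ls\|f\|_*+\max_j\big(t_j^\g|\phi(a_j)|+t_j^{\g+1}|\n\phi(a_j)|\big).
$$
\end{lem}

\begin{pf}
Suppose that the left side equals $1$ and the right side tends to $0$. Take any sequence of indices $j$. Along a subsequence, $t_j^\g\phi(a_j+t_j\,\cdot)$ converges in $C^1_{loc}$ to a function $\phi_\infty$ with
$$
|\phi_\infty|\ls U,\qquad -\Delta\phi_\infty=pU^{p-1}\phi_\infty+c\,U^p\sum_k(\lim\fc_{jk})\chi_k,\qquad c>0.
$$
Testing with the $Z_k$ gives $\lim\fc_{jk}=0$. So $\phi_\infty$ is a combination of the $Z_k$. Since $\phi_\infty$ and $\n\phi_\infty$ vanish at $0$, we get $\phi_\infty=0$.

Hence $|\fc|\to0$, and $\phi/W\to0$ uniformly on $\bigcup_j\{|y_j|\le L\}$ for each $L$. By \eqref{Wp}, $\|W^{p-1}\phi\|_*\to0$. The equation now gives $\|\phi\|_W\to0$, a contradiction.
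\end{pf}

\begin{pro}\label{red}
Consider an admissible sequence of configurations.
\begin{enumerate}
\item[i)] For $t$ small there is a unique small pair $(\phi,\fc)$ such that $u:=W+\phi$ solves $(\mathcal N_{\widetilde K})$ and $\phi(a_j)=0$, $\n\phi(a_j)=0$ for all $j$. It depends continuously on the configuration, and $\|\phi\|_W+|\fc|\la t^2$.
\item[ii)] If $u$ solves $(\mathcal N_K)$, $\|u-W\|_W\to0$, and $u(a_j)=\delta_j(a_j)$, $\n u(a_j)=0$ for all $j$, then $\|u-W\|_W\la t^2$.
\end{enumerate}
\end{pro}

\begin{pf}
The equation for $\phi=u-W$ is that of Lemma \ref{lin} with
$$
f=(KW^p+\Delta W)+\Big[\widetilde K\big((W+\phi)^p-W^p\big)-pKW^{p-1}\phi\Big].
$$
The bracket vanishes at $(\phi,\fc)=0$. On the set $\|\phi\|_W+|\fc|\le\epsilon\le1/2$ it is Lipschitz into $\|\cdot\|_*$ with constant $O(\epsilon)$. By Lemma \ref{lin} and the Fredholm alternative, the linear problem with the conditions of i) is uniquely solvable, with a uniform bound. So i) follows from \eqref{res} and the contraction principle.

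In ii) we have $\fc=0$, and the last term in Lemma \ref{lin} is $O(t^2)$ by \eqref{rho}. Thus $\|\phi\|_W\le O^*(t^2)+o(\|\phi\|_W)$.
\end{pf}

Let $u$ be as in i) or ii), with $\widetilde K=K$ in the second case. Let $\cY$ be a combination of translation, rotation and dilation fields of $\R^n$ with bounded coefficients. Put
$$
\cI_j(\cY):=\frac1{p+1}\int_{B_j}(\cY K)\,u^{p+1},\qquad \cB_j(\cY):=\frac1{p+1}\int_{B_j}\cY(K-\widetilde K)\,u^{p+1}.
$$
Let $D_j:=(x-a_j)\cdot\n$. An integration by parts gives, up to a positive factor bounded above and below,
\begin{equation}\label{mult}
\cB_j(D_j)=\fc_{j0}+o\big(\max_k|\fc_{jk}|\big),\qquad t_j\,\cB_j(\cY)=\sum_{k=1}^n\cY_k(a_j)\,\fc_{jk}+o\big(\max_k|\fc_{jk}|\big).
\end{equation}
So $u$ solves $(\mathcal N_K)$ if and only if the \emph{balancing conditions} $\cB_j(\cY)=0$ hold for all $j$ and $\cY$.

\begin{pro}\label{bal}
With $c_1:=(n-2)|\mathbb S^{n-1}|c_0^2$, we have
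$$
\cB_j(\cY)=\cI_j(\cY)+c_1m_j\Big(\cY H_j+\frac\g n(\dv\cY)H_j\Big)(a_j)+O^*\big(t\,m_jh_j+t_j^n\big).
$$
\end{pro}

\begin{pf}
By the Pohozaev identity,
$$
\cI_j(\cY)-\cB_j(\cY)=\int_{\partial B_j}\Big(\cY u+\frac\g n(\dv\cY)u\Big)\partial_\nu u-\Big(\frac{|\n u|^2}2-\frac{\widetilde Ku^{p+1}}{p+1}\Big)\cY\cdot\nu .
$$
Let $\hat u:=c_0(m_j|x-a_j|^{2-n}+H_j)$. Proposition \ref{red}, \eqref{rho} and interior gradient estimates give, on $\partial B_j$,
$$
|\hat u|+\rho_j|\n\hat u|\ls m_j\rho_j^{2-n},\qquad |u-\hat u|+\rho_j|\n(u-\hat u)|\la t^2m_j\rho_j^{2-n}.
$$
We may therefore drop the term $u^{p+1}$ and replace $u$ by $\hat u$. The error is $O^*(t^2m_j^2\rho_j^{2-n})$, which has the stated size by \eqref{rho}. Since $\hat u$ is harmonic in $B_j\setminus\{a_j\}$, the resulting integral does not depend on the radius. Letting the radius tend to zero gives the formula.
\end{pf}

We call the middle term in Proposition \ref{bal} the \emph{interaction}. It is always $O^*(m_jh_j)$. It is $O(m_jh_j)$ if the other centres stay away from $a_j$. For $D_j$, for $\cX:=x\cdot\n$ and for a rotation $\cY$ about the origin, it equals respectively
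\begin{equation}\label{int}
c_1\g\,m_jh_j,\qquad c_1\g\sum_{i\ne j}m_im_j\frac{|a_i|^2-|a_j|^2}{|a_i-a_j|^n},\qquad 2c_1\g\sum_{i\ne j}m_im_j\frac{\cY(a_j)\cdot a_i}{|a_i-a_j|^n}.
\end{equation}

\section{The curvature and the expansion of the balancing conditions}

From now on $n\ge n_0$ is odd. By adding dummy variables in (D), we assume that $r+1$ is a perfect square. Write the points of $\Sn$ as $(\zeta,z)\in\R^n\times\R$ and let $\theta:=\zeta/|\zeta|$. Unless otherwise stated we use the chart $x=\zeta/(1-z)$, in which
$$
\theta=\frac x{|x|},\qquad |x|^2=\frac{1+z}{1-z},\qquad \cX\theta=0,\qquad \cX z=1-z^2,\qquad \cX\zeta=-z\zeta .
$$
We split the vectors of $\R^n$ as $(X,v,Y)$, where
$$
X=(X_0,\dots,X_r)\in\R^{r+1},\qquad v\in\R,\qquad Y=(Y_0,\dots,Y_r,Y')\in(\R^2)^{r+1}\times\R^{n-3r-4}.
$$
The group $G:=O(2)^{r+1}\times O(n-3r-4)$ acts on $Y$. Let $e_0,\dots,e_r$ be the standard basis of $\R^{r+1}$, and set
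$$
R_l:=|X-\tfrac35e_l|^2+v^2+|Y|^2-|Y_l|^2,\qquad 0\le l\le r.
$$
The equator $\{z=0\}$ contains the $r$-sphere $\Sigma:=\{v=0,\ Y=0\}$ and the circles $C_l:=\{R_l=0\}$. These sets are disjoint. Let $\cZ$ be their union together with the two poles. Finally, put
$$
J:=\frac{(n-1)(n-4)}2,\qquad B:=J+1+\Big\lfloor\frac{3n}8\Big\rfloor,\qquad g(z):=\int_0^z\tau^{4n}(1-\tau^2)^n\,d\tau .
$$
Near $\cZ$ we define a function $f$ of $\theta$ alone by
$$
f:=v^{J+2}-v|Y|^{n-1}\ \mbox{ near }\Sigma,\qquad f:=-R_l^{(n-3)/2}\ \mbox{ near }C_l,\qquad f:=0\ \mbox{ near the poles}.
$$
These expressions are polynomials in $\theta$ because $n$ is odd. The next lemma is proved in the appendix.

\begin{lem}\label{poly}
There is a $G$-invariant polynomial $K_*$ with rational coefficients such that $\cX K_*>0$ on $\Sn\setminus\cZ$ and $K_*-f-g=O(\dist(\cdot,\cZ)^{2B})$ near $\cZ$.
\end{lem}

Fix a small rational $\varepsilon>0$ and let $\bar K:=1+\varepsilon K_*$. Set $x_*:=(r+1)^{-1/2}\in\mathbb Q$, $X_*:=(x_*,\dots,x_*)$ and
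$$
q:=\g+1+\frac{\g^2}{\g-1},\qquad \Phi(\tau):=\frac\tau{x_*}\Big(\frac{5-3\tau}{5-3x_*}\Big)^q .
$$
Since $n$ is large, $\Phi'(x_*)\ne0$. The Taylor polynomial $\hat\Phi$ of $\Phi$ at $x_*$ of degree $4J$ has rational coefficients. Put
$$
\xi_l:=\hat\Phi(X_l)-\hat\Phi(X_0),\qquad 1\le l\le r .
$$
With $P$ as in (D), let $Q(b_1,\dots,b_r):=b_1^dP(b_2/b_1,\dots,b_r/b_1)$. We define
\begin{align}
F_s(X,v)&:=(\xi_1^J-\kappa v)^2+(s\xi_2-\xi_1)^2+Q(\xi)^2+|X-X_*|^{4J}-\tfrac14\kappa^2v^2,\label{F}\\
K=K_s&:=\bar K+\eta\,z\,v^BF_s(X,v).\label{K}
\end{align}
In \eqref{K}, $X$ and $v$ are components of $\zeta$. The number $\kappa$ is rational and satisfies $|\kappa-\kappa_*|<\kappa_*/10$, where $\kappa_*$ is the constant of Proposition \ref{count} below, which depends only on $\bar K$. The number $\eta>0$ is rational and small. Thus $K_s$ is a $G$-invariant rational polynomial whose degree is bounded in terms of $n$. It is as close to $1$ in $C^\ell$ as we wish. The estimates of this section and of the next one are uniform in $s\in[0,1]$ and in small $\eta$.

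\begin{lem}\label{flat}
For $\eta$ small, the critical set of $K$ is $\cZ$, and
$$
|\n K|\asymp\begin{cases}R_l(\theta)^{(n-4)/2}+z^{4n}&\mbox{near }C_l,\\ |Y|^{n-1}+|v||Y|^{n-2}+|v|^{J+1}+z^{4n}&\mbox{near }\Sigma,\\ |\zeta|^{2n+1}&\mbox{near the poles.}\end{cases}
$$
On bounded subsets of any stereographic chart,
\begin{equation}\label{Fl}
|\n K(x')-\n K(x)|\le\tfrac12|\n K(x)|+C|x'-x|^{\beta-1}.
\end{equation}
Here one can take $\beta=n-3$ for all $x$, and $\beta=n-1$ for $x$ near $\Sigma$ or near a pole.
\end{lem}

\begin{pf}
Away from $\cZ$ we have $\cX K>0$. Near $\cZ$, the function $K-1-\varepsilon(f+g)$ vanishes to order $B$, so its first and second derivatives are negligible compared with the displayed quantities. The only possible cancellation is in $\partial_vf=(J+2)v^{J+1}-|Y|^{n-1}$. Where these two terms are comparable we have $|v|\ge|Y|$, and then $|\partial_Yf|\gtrsim|Y|^{n-1}$. This proves the first assertion.

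A term by term comparison now gives $|\n^2K|\ls|\n K|^{1-1/(\beta-1)}$. Hence $|\n K|^{1/(\beta-1)}$ is Lipschitz, and
$$
|\n K(x')-\n K(x)|\ls|x'-x|\big(|\n K(x)|^{1/(\beta-1)}+|x'-x|\big)^{\beta-2}.
$$
Young's inequality yields \eqref{Fl}.
\end{pf}

We now expand the integrals $\cI_j$. By Proposition \ref{red} and \eqref{rho},
\begin{equation}\label{prof}
u\asymp\delta_j\quad\mbox{and}\quad u=\delta_j\big(1+O^*(t\jp{y_j})\big)\qquad\mbox{in }B_j .
\end{equation}
We use two elementary facts repeatedly. The moments of $U^{p+1}$ of order less than $n$ are finite. Also, for a Lipschitz function $\psi$ and $k>n$,
\begin{equation}\label{high}
\int_{B_j}|\psi|^k\delta_j^{p+1}\ls|\psi(a_j)|^k+t_j^n .
\end{equation}
Let $z_j:=z(a_j)$, and let $v_j$ be the $v$-component of $\theta(a_j)$. We consider two kinds of bubbles, both with $|z_j|\ls t^{1/5}$.
\begin{itemize}
\item A \emph{ring bubble} on $C_l$ has $a_j=\hat a_j+t_j\s_j$ with $\s_j$ bounded, where $\hat a_j$ is the point of the cone $\R_+C_l$ nearest to $a_j$.
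\item A \emph{central bubble}, always given the index $0$, has $\theta(a_0)=(X,v,Y)$ with $v\to0$ and $|Y|\la t$. We write $t_0\s_0$ for the $Y$-component of $a_0$.
\end{itemize}
Near $\cZ$ we have $\cX K=\varepsilon(1-z^2)g'(z)+O(|v|^B+\dist(\cdot,\cZ)^{2B-1})$. So for both kinds of bubbles
\begin{equation}\label{IX}
z_j^{4n}\ls|\cI_j(\cX)|+|v_j|^B+t_j^n,\qquad |\cI_j(\cX)|\ls z_j^{4n}+|v_j|^B+t_j^n .
\end{equation}

For a ring bubble, let $\mathfrak q$ be the quadratic part of $R_l\circ\theta$ at $\hat a_j/|\hat a_j|$. It is positive definite on the normal space of the cone. For $\s$ in that space put
$$
\Psi(\s):=\frac\varepsilon{p+1}\int_{\R^n}\mathfrak q(\s+y)^{(n-3)/2}\,U^{p+1}(y)\,dy .
$$
This function is even and has positive definite Hessian. By symmetry, $\Psi(0)$ is the same for all ring bubbles.

\begin{pro}\label{ring}
For a ring bubble with $z_j^{4n}\la t_j^{n-3}$, and a unit normal vector $e$, we have
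\begin{align*}
\cI_j(\partial_e)&=-t_j^{n-4}\big(\partial_e\Psi(\s_j)+O(t^{1/5})\big),\\
\cI_j(D_j)&=-t_j^{n-3}\big((n-3)\Psi(\s_j)-\s_j\cdot\n\Psi(\s_j)+O(t^{1/5})\big).
\end{align*}
\end{pro}

\begin{pf}
In $B_j$, Taylor's formula gives
$$
\n f=-\n\big[\mathfrak q(x-\hat a_j)^{(n-3)/2}\big]+O\big((t^{1/5}+|x-\hat a_j|)\,|x-\hat a_j|^{n-4}\big).
$$
We insert this and \eqref{prof} in $\cI_j$. Only moments of order at most $n-2$ occur, and we obtain the stated terms. As in \eqref{high}, the rest of $K$ contributes $O(z_j^{4n}+t_j^n)$ to the first integral and $O(t_jz_j^{4n}+t_j^n)$ to the second.
\end{pf}

For a central bubble, let $y_Y$ denote the $Y$-component of $y$ and put
$$
\Psi_*(\s):=\frac\varepsilon{p+1}\int_{\R^n}|\s+y_Y|^{n-1}U^{p+1}(y)\,dy,\qquad \Theta:=t_0^{n-1}\jp{\s_0}^{n-1}+|v|^{J+1}.
$$
Note that $\Psi_*(\s)\asymp\jp\s^{n-1}$ and $|\n\Psi_*(\s)|\asymp|\s|\jp\s^{n-3}$.

\begin{pro}\label{cen}
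Let $c_2:=\varepsilon(J+2)S_n/(p+1)$. For a central bubble and the translations $\partial_v$, $\partial_Y$ of $\R^n$, we have
\begin{align*}
\cI_0(\partial_v)&=c_2v^{J+1}-t_0^{n-1}\Psi_*(\s_0)+o(\Theta)+O(z_0^{4n}),\\
\cI_0(\partial_Y)&=-v\,t_0^{n-2}\big(\n\Psi_*(\s_0)+o(\jp{\s_0}^{n-2})\big)+O(\Theta+z_0^{4n}),\\
\cI_0(D_0)&=-v\,t_0^{n-1}\big((n-1)\Psi_*(\s_0)-\s_0\cdot\n\Psi_*(\s_0)+o(\jp{\s_0}^{n-2})\big)+O^*(t\Theta+tz_0^{4n}).
\end{align*}
For a rotation $\cY$ of the variable $X$, we have $\cI_0(\cY)=O(|v|^B+t_0^n)$.
\end{pro}

\begin{pf}
At $x=a_0+t_0y$, the $Y$-component of $\theta$ is $t_0(\s_0+y_Y)/|x|$ and the $v$-component is $v(x)=v+O(t_0|y|)$. The terms with $\Psi_*$ come from $-v|Y|^{n-1}$, by \eqref{prof} and dominated convergence. Replacing $v(x)$ by $v$ in them costs $O(\Theta)$ in the second line and $O(t_0|\ln t_0|\,\Theta)$ in the third. Next,
$$
\int_{B_0}v(x)^{J+1}u^{p+1}=(S_n+o(1))\,v^{J+1}+O(t_0|v|^J+t_0^n)=S_nv^{J+1}+o(\Theta),
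$$
which gives the term with $c_2$. The same bounds show that $\partial_vf$ contributes $O(\Theta)$ to the second line and $O^*(t\Theta)$ to the third. By \eqref{high}, the gradient of the rest of $K$ contributes $O(z_0^{4n}+|v|^{B-1}+t_0^n)$ to the first two lines, and $O(t_0z_0^{4n}+t_0|v|^{B-1}+t_0^n)$ to the third. Finally, rotations of $X$ preserve $f$ and $g$ near $\Sigma$, so the last assertion follows from \eqref{high}.
\end{pf}

Given a central bubble, set
$$
\mu:=t_0^{\g^2/(\g-1)},\qquad \Lambda:=t_0^{-\frac{n-1}{J(J+1)}} .
$$
These will be the size of the masses $m_j$ of the ring bubbles and the size of their number. Since $1/(\g-1)=(n-1)/J$, we have
\begin{equation}\label{scales}
\Lambda\to\infty,\qquad \Lambda^J\la1,\qquad \mu\Lambda=\Lambda^{-J}t_0^{\g+1},\qquad \mu\la t\,m_0,\qquad \Lambda^{-JB}=t_0^{\,n-\frac14+O(1/n)},
\end{equation}
with an absolute constant in the last exponent.

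We call an admissible configuration \emph{regular} if it consists of one central bubble and of $k_l$ ring bubbles on each $C_l$, and if
\begin{gather*}
\s_0\to0,\qquad z_0^{4n}=o(t_0^{n-1}),\qquad v\asymp\Lambda^{-J},\qquad \textstyle\sum_lk_l\asymp\Lambda,\\
z_j^{4n}\la t_j^{n-3},\qquad m_j\asymp\mu,\qquad h_j=m_0|a_0-a_j|^{2-n}\big(1+O^*(t)\big)\qquad(j\ge1).
\end{gather*}
In that case a ring bubble on $C_l$ satisfies $m_jh_j\asymp t_j^{n-3}$ and
\begin{equation}\label{dist}
|a_0-a_j|^2=\tfrac25(5-3X_l)+O(t^{1/5}).
\end{equation}
The next result shows that the position of the central bubble counts the ring bubbles.

\begin{pro}\label{count}
Consider a regular configuration. Assume that $\cB_j=0$ for $j\ge1$, and that $\cB_0$ vanishes on $D_0$, on $\partial_v$ and on the rotations of $X$. Then there is $\lambda\in\R$ such that
$$
k_l=\lambda\,\Phi(X_l)+O(\Lambda t^{1/5}),\qquad 0\le l\le r .
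$$
If $X\to X_*$, then $\lambda\asymp\Lambda$ and $\lambda^{-J}=(\kappa_*+o(1))\,v$, where $\kappa_*>0$ depends only on $\bar K$.
\end{pro}

\begin{pf}
In this proof $c$ denotes various positive constants which depend only on $\bar K$. For a bubble on $C_l$, Propositions \ref{bal} and \ref{ring} give first $\s_j=O(t^{1/5})$, and then $t_j^{\g-1}=c\,h_j(1+O(t^{1/5}))$. By \eqref{dist},
\begin{equation}\label{mass}
m_j=c\,\mu\,(5-3X_l)^{-\g^2/(\g-1)}\big(1+O(t^{1/5})\big).
\end{equation}
We have $m_0h_0\asymp m_0\mu\Lambda\asymp vt_0^{n-1}$. For a rotation $\cY$ of $X$, Proposition \ref{cen} and \eqref{scales} give $\cI_0(\cY)\la t^{3/4}m_0h_0$. So, by \eqref{int}, \eqref{dist} and \eqref{mass}, the vector $\sum_lk_l(5-3X_l)^{-q}e_l$ is parallel to $X$ up to an error $O(\Lambda t^{1/5})$. This is the first assertion.

The condition $\cB_0(\partial_v)=0$ gives $v=(c+o(1))\Lambda^{-J}$. The condition $\cB_0(D_0)=0$ gives $m_0h_0=(c+o(1))vt_0^{n-1}$. If $X\to X_*$, then \eqref{mass} and \eqref{scales} yield $\sum k_l=(c+o(1))\Lambda$. Hence $\lambda=(c+o(1))\Lambda$.
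\end{pf}

\begin{pro}\label{KWe}
For a regular configuration,
$$
\int_{\R^n}(\cX K)\,u^{p+1}=\int_{\R^n}(\cX\bar K)\,u^{p+1}+\eta\,v^B\big(S_nF_s(X,v)+O(t^{1/5})\big).
$$
\end{pro}

\begin{pf}
As functions on $\Sn$, we have $\cX(K-\bar K)=\eta\,v^B(F_s+O(z^2))$. By \eqref{prof}, the ball $B_0$ contributes the stated term up to an error $O(\eta t_0^n)$. Since $\rho_0\asymp1$ and $\sum m_j\asymp m_0$, estimate \eqref{tail} shows that the complement of $B_0$ contributes $O(\eta t_0^n)$. Finally $t_0^n\la t^{1/4}v^B$ by \eqref{scales}.
\end{pf}

\section{Asymptotic behavior of blowing up solutions}

In this section we prove the following statement. No bound on the energy and no symmetry of $u$ is assumed.

\begin{pro}\label{sound}
There is $\eta_0>0$ with the following property. If $0<\eta\le\eta_0$, $\alpha$ is a positive integer and $u$ solves $(\mathcal N_{K_{1/\alpha}})$, then $P(\alpha,b_3,\dots,b_r)=0$ for some integers with $|b_l|\le\|u\|^2$.
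\end{pro}

Consider any sequence of triples $(\eta,\alpha,u)$ with $\eta\to0$. It suffices to prove the conclusion along a subsequence. We have $\max u\to\infty$. Indeed, $\max u\gtrsim1$ by the equation, so a bounded subsequence would converge to a solution of $(\mathcal N_{\bar K})$. This is excluded by \eqref{KW} and Lemma \ref{poly}.

\begin{lem}\label{struct}
There are finite sets $\cA\subset\Sn$, approaching $\cZ$, with the following property. In every stereographic chart whose pole stays away from $\cA$, there is an admissible configuration for which $u$ satisfies the assumptions of Proposition \ref{red} ii). Its centres are at distance $o(t_j)$ from the points of $\cA$.
\end{lem}

\begin{pf}
To a local maximum $a$ of $u$ with $u(a)\ge1$, we attach the scale $t_a$ of the bubble with the same height, in the chart centred at $a$. Let $\cA$ be the set of those $a$ for which $u(t_a\,\cdot)/u(a)$ is within a small fixed distance of $U/U(0)$ in $C^2(B(0,1))$. Each $a\in\cA$ is the only critical point of $u$ in a ball of radius $\asymp t_a$. The set $\cA$ is finite. By \cite{CGS}, it contains the absolute maximum, and
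\begin{equation}\label{sph}
u\ls\dist(\cdot,\cA)^{-\g}.
\end{equation}
Indeed, if \eqref{sph} failed, rescaling at a maximum point of $\dist(\cdot,\cA)^\g u$ would produce a bubble, and hence a new point of $\cA$.

Let $t:=\min t_a\to0$. Let $\varrho$ be half the least distance between two points of $\cA$, or $1$ if this is smaller or if $\cA$ is a single point. We claim that
\begin{equation}\label{sep}
\varrho\gtrsim t^{1/(n-2)} .
\end{equation}
Suppose that $\varrho^{n-2}=o(t)$. The two points of a closest pair have scales $O(\varrho)$. Rescale $u$ by $\varrho$ around them. The rescaled functions are not locally bounded, since their limit would be an entire positive solution with two critical points. By \eqref{sph} and the first assertion of Lemma \ref{iso}, there is $a\in\cA$ at distance $O(\varrho)$ from the pair with $t_a=o(\varrho)$.

Let $a'\ne a$ be a point of the pair. After exchanging $a$ and $a'$ if necessary, we have $t_a\le t_{a'}\ls\varrho$. Then $\int_{B(a',\varrho/4)}u^p\gtrsim t_a^\g$, and Lemma \ref{iso} at $a$ gives $t_a^\g\varrho^{2-n}\ls t_a^{\g-1}$. This contradiction proves \eqref{sep}.

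We can now apply Lemma \ref{iso} at a point of scale $t$. It yields
$$
\sum_{a\in\cA}t_a^\g\ls\int_{\Sn}u^p\ls t^{\g-1}.
$$
So $t_a=o(\varrho)$ for all $a\in\cA$, and Lemma \ref{iso} applies uniformly at all of them. It gives $|\n K(a)|\ls t_a$. It also shows that $u$ is at most twice the corresponding bubble in $B(a,\rho)$, for a common radius $\rho\asymp t^{1/(n-2)}$. Outside these balls, \eqref{sph} and Harnack's inequality give $\rho^nu^p\ls t^{\g-1}$, so $u\to0$ uniformly there.

Let $\mathcal G$ be the Green operator of the conformal Laplacian of $\Sn$, and let $W$ be the sum of the bubbles. In $u=\mathcal G(Ku^p)$, each ball contributes its bubble times $1+o(1)$, uniformly on $\Sn$. This follows from the local convergence to $U$ and from $\Gamma(U^p1_{|y|>L})\ls U/L$. Hence
$$
u=(1+o(1))\,W+o(1)\,\mathcal Gu .
$$
Since $\mathcal GW\ls W$, we get $\|u-W\|_W\to0$. In a given chart, a change of $o(t_j)$ in each centre and each scale achieves $u(a_j)=\delta_j(a_j)$ and $\n u(a_j)=0$.
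\end{pf}

Thus Proposition \ref{bal} holds, with $\cB_j=0$ for every $j$.

\begin{lem}\label{loc}
Exactly one bubble is a central bubble. All the others are ring bubbles, and they satisfy $m_jh_j\ls t_j^{n-3}$ and $z_j^{4n}\la t_j^{n-3}$.
\end{lem}

\begin{pf}
We first use a chart whose pole is not in $\cZ$. Let $\beta$ be the exponent in \eqref{Fl} at $a_j$. The balancing conditions for the translations and for $D_j$ give
$$
|\n K(a_j)|\ls t_j^{\beta-1}+O^*(m_jh_j),\qquad m_jh_j\ls t_j|\n K(a_j)|+t_j^\beta .
$$
Therefore
\begin{equation}\label{crude}
m_jh_j\ls t_j^\beta,\qquad |\n K(a_j)|\ls t_j^{\beta-1}.
\end{equation}
If two centres were near the union of $\Sigma$ and the poles, the one with the smaller scale would satisfy $t_j^{n-2}\ls m_jh_j\ls t_j^{n-1}$. So there is at most one such centre.

Suppose that no centre is near $\Sigma$. By \eqref{crude} and Lemma \ref{flat}, the $v$-component of $\zeta$ is $O(t^{1/5})$ at every centre. Since $|\cX(K-\bar K)|\ls\eta|v|^B$, we get from \eqref{KW} and \eqref{tail}
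$$
\Big(\sum m_j\Big)^{p+1}\ls\int(\cX\bar K)\,u^{p+1}=-\int\cX(K-\bar K)\,u^{p+1}\ls\eta\Big(\sum m_j\Big)^{p+1}.
$$
This is impossible as $\eta\to0$.

Hence exactly one centre is near $\Sigma$, and none is near a pole. We may now use the chart $x=\zeta/(1-z)$, in which \eqref{crude} holds as well. By \eqref{crude} and Lemma \ref{flat}, the bubbles are of the stated kinds. The bound on $z_j$ follows from \eqref{IX} and $\cB_j(\cX)=0$.
\end{pf}

\begin{lem}\label{core}
We have $\s_0\to0$, $z_0^{4n}=o(t_0^{n-1})$, $v\asymp\Lambda^{-J}$ and $\sum_{j\ge1}m_j\asymp\mu\Lambda$.
\end{lem}

\begin{pf}
We use Proposition \ref{cen} and \eqref{IX}. All interactions of the central bubble are $O(m_0h_0)$. Since $v\to0$, the conditions for $D_0$ and $\cX$ give
$$
m_0h_0\le o(\Theta)+O^*(tz_0^{4n}),\qquad z_0^{4n}\ls m_0h_0+o(\Theta).
$$
So $m_0h_0+z_0^{4n}=o(\Theta)$. The condition for $\partial_v$ now gives $v^{J+1}\asymp t_0^{n-1}\jp{\s_0}^{n-1}\asymp\Theta$. In particular $1/|v|\la1$. As $t_0\jp{\s_0}\la t$, it follows that $\Theta=o(|v|t_0^{n-2}\jp{\s_0}^{n-2})$.

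The condition for $\partial_Y$ then gives $\n\Psi_*(\s_0)=o(\jp{\s_0}^{n-2})$. Hence $\s_0\to0$ and $|v|\asymp\Lambda^{-J}$. Returning to $D_0$, we find that $v>0$ and $m_0h_0\asymp vt_0^{n-1}$. Since $h_0\asymp\sum_{j\ge1}m_j$, the last assertion follows from \eqref{scales}.
\end{pf}

It remains to exclude tight clusters on the circles.

\begin{lem}\label{reg}
The configuration is regular.
\end{lem}

\begin{pf}
For $j\ge1$ we have $m_0\ls h_j\ls t_j^{\g-1}$, so $m_j\gtrsim\mu$. By Lemma \ref{core}, $N\ls\Lambda$ and $m_j\ls\mu\Lambda$. In particular $N^n\la1$ and $m_j\la\mu$.

Let $T$ be the maximum of $m_im_j|a_i-a_j|^{1-n}$ over the pairs of distinct bubbles on a common circle, and $T:=0$ if there are none. Then
\begin{equation}\label{mut}
\sum_{i\ne0,j}m_im_j|a_i-a_j|^{2-n}\la T+\mu^2\qquad(j\ge1).
\end{equation}
We claim that $T\la t\mu m_0$.

Suppose that the maximum is attained on $C_l$. For a bubble on $C_l$, let $\vartheta_j$ be the polar angle of $Y_l(a_j)$. These centres are within $O(t^{1/5})$ of $C_l$. So, by \eqref{adm}, their mutual distances are comparable to their angular distances. If the angular distance of the maximizing pair is at least $\pi/N$, then $T\la\mu^2\la t\mu m_0$. Assume that it is smaller.

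The rotation of the plane $Y_l$ preserves $K$, and $|Y_l(a_i)|\la t$ for every bubble which is not on $C_l$. By \eqref{int} and \eqref{mut}, the balancing condition of a bubble $j$ on $C_l$ for this rotation reads
\begin{equation}\label{tang}
\sum_{i\ {\rm on}\ C_l,\ i\ne j}m_im_j\,|Y_l(a_i)|\,|Y_l(a_j)|\,\frac{\sin(\vartheta_i-\vartheta_j)}{|a_i-a_j|^n}=O^*\big(t(\mu m_0+T)\big).
\end{equation}
Some gap between consecutive angles has length at least $2\pi/N$. Measure the angles in $[0,2\pi)$ from the middle of that gap. Let $\vartheta_*$ be the smaller angle of the maximizing pair, and sum \eqref{tang} over all $j$ with $\vartheta_j\le\vartheta_*$.

The terms with $\vartheta_i\le\vartheta_*$ cancel in pairs. Among the other terms, those with $\vartheta_i-\vartheta_j\le\pi$ are nonnegative, and the maximizing pair contributes $\gtrsim T$. Those with $\vartheta_i-\vartheta_j>\pi$ have $|a_i-a_j|\gtrsim1/N$, and they contribute $O^*(\mu^2)$. Thus $T\la\mu^2+t(\mu m_0+T)$, which proves the claim.

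Now \eqref{mut} gives $h_j=m_0|a_0-a_j|^{2-n}(1+O^*(t))$. Propositions \ref{bal} and \ref{ring} give $\s_j\to0$, and then $t_j^{\g-1}\asymp h_j\asymp m_0$. So $m_j\asymp\mu$ and $\sum k_l\asymp\Lambda$.
\end{pf}

\begin{pfn}{Proposition \ref{sound}}
Since $\cX\bar K\ge0$, identity \eqref{KW} and Proposition \ref{KWe} give $F_s(X,v)\le Ct^{1/5}$, where $s=1/\alpha$. As $1/v\la1$, we have $t^{1/5}=o(v^4)$. By \eqref{F},
\begin{equation}\label{small}
(\xi_1^J-\kappa v)^2+(s\xi_2-\xi_1)^2+Q(\xi)^2+|X-X_*|^{4J}\le\big(\tfrac14+o(1)\big)\kappa^2v^2 .
\end{equation}
In particular $X\to X_*$ and $\hat\Phi(X_l)=\Phi(X_l)+O(v^2)$. Consider the integers $b_l:=k_l-k_0$. Proposition \ref{count} gives
$$
\xi_l=\frac{b_l}\lambda+O(v^2),\qquad |b_l|\ls\lambda,\qquad \lambda\to\infty,\qquad \kappa_*v\lambda^J\to1 .
$$

By the first term of \eqref{small} and the choice of $\kappa$, we have $(\lambda\xi_1)^J\in[\frac13,2]$. Hence $b_1=\pm1$. The second term gives $|b_2/\alpha-b_1|\ls\lambda^{1-J}$. So $\alpha\ls\lambda$, and then $|b_2-\alpha b_1|\ls\lambda^{2-J}\to0$. The third term gives $|Q(b)|\ls\lambda^{d-J}\to0$.

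Both $b_2-\alpha b_1$ and $Q(b)$ are integers, so they eventually vanish. Therefore
$$
P(\alpha,b_3/b_1,\dots,b_r/b_1)=0 .
$$
Finally $|b_l|\le N\le\|u\|^2$, because each ball $B_j$ contributes $S_n+o(1)>1$ to $\|u\|^2=\int Ku^{p+1}$.
\end{pfn}

\section{Construction of blowing up solutions}

We now fix a small rational $\eta\in(0,\eta_0]$. In this section the constants may depend on $\eta$ and $\alpha$.

\begin{pro}\label{exist}
If $\alpha\in A$, then $(\mathcal N_{K_{1/\alpha}})$ has a sequence of solutions with $\|u\|\to\infty$.
\end{pro}

\begin{pf}
Choose integers $b_0=0$, $b_1=1$, $b_2=\alpha$, $b_3,\dots,b_r$ with $Q(b_1,\dots,b_r)=0$. Let $k_l:=k+b_l$, where $k\to\infty$.

\medskip
\noindent\emph{Step 1. The configurations.}
Let $G_k\subset G$ be the product of $O(n-3r-4)$ and of the dihedral groups of the regular $k_l$-gons with a vertex at $(1,0)$. We take a central bubble with $Y=0$. For each $l$ we take the $G_k$-orbit of one ring bubble, whose centre lies in
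$$
E_l:=\{Y_l\in\R\times\{0\},\ \ Y_{l'}=0\mbox{ for }l'\ne l,\ \ Y'=0\}
$$
and has $Y_l$ near $(\frac45,0)$. We give this bubble the index $(l)$. As parameters we use a number $\tau\in[0,1]$, defined by
$$
z_0=\tau\,t_0^{(3n-1)/(12n)},
$$
and the vector ${\bf w}$ whose components are
$$
\s_{(l)},\qquad w_l:=\frac{t_{(l)}^{\g-1}}{t_0^{\g}},\qquad w_l':=\frac{z_{(l)}-z_0}{t_0^{1/2}},\qquad \hat X:=\frac X{|X|},\qquad w'':=v\Lambda^J,\qquad w''':=\frac\Lambda k .
$$
The vector ${\bf w}$ ranges in a fixed compact set on which $w_l$, $w''$ and $w'''$ are positive.

Then $t^{\g-1}\asymp t_0^\g\asymp\sum m_j$. The distances between the centres are $\gtrsim1/k$, and $k^n\la1$. By \eqref{scales}, the configurations are admissible and regular. Let $(u,\fc)$ be given by Proposition \ref{red} i). By uniqueness, $u$ and $\widetilde K$ are $G_k$-invariant. So the vector $(\fc_{j1},\dots,\fc_{jn})$ lies in $E_l$ for $j=(l)$, and in $\{Y=0\}$ for $j=0$.

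\medskip
\noindent\emph{Step 2. All the balancing conditions but one.}
For the bubble $(l)$ we impose the conditions for the normal translations in $E_l$, for $D_{(l)}$ and for $\cX$. For the central bubble we impose those for the rotations of $X$, for $\partial_v$ and for $D_0$.

Consider first $\cB_{(l)}(\cX)$. By \eqref{int}, the interaction with the central bubble is $-w_l'$ times a factor $\asymp\mu m_0t_0^{1/2}$. The other interactions and the error in Proposition \ref{bal} are $O^*(t\mu m_0)$. By \eqref{IX}, $\cI_{(l)}(\cX)=O(t_0^{n-1/3})=o(\mu m_0t_0^{1/2})$.

The other conditions are expanded by Propositions \ref{bal}, \ref{ring} and \ref{cen} and by \eqref{dist}. After division by nonzero factors, the whole system converges, uniformly in $({\bf w},\tau)$, to
\begin{align*}
&\n\Psi(\s_{(l)})=0,\\
&w_l\big((n-3)\Psi(\s_{(l)})-\s_{(l)}\cdot\n\Psi(\s_{(l)})\big)=c_3(5-3\hat X_l)^{-\g},\\
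&w_l'=0,\\
&\Big[\sum_lw_l^{\g/(\g-1)}(5-3\hat X_l)^{-\g-1}e_l\Big]^\perp=0,\\
&c_2(w'')^{J+1}=\Psi_*(0),\\
&w''w'''=c_4\sum_lw_l^{\g/(\g-1)}(5-3\hat X_l)^{-\g}.
\end{align*}
Here $c_3,c_4>0$, and $\perp$ denotes the component orthogonal to $\hat X$.

This system is triangular. The first three lines give $\s_{(l)}=0$, $w_l=c(5-3\hat X_l)^{-\g}$ and $w_l'=0$. The fourth line then says that the numbers $\Phi(\hat X_l)$ are equal. It has the solution $\hat X=X_*$, which is nondegenerate because $\Phi'(x_*)\ne0$. The last two lines determine $w''>0$ and $w'''>0$. We obtain a nondegenerate zero ${\bf w}_*$.

Fix a small ball around ${\bf w}_*$. For $k$ large and every $\tau$, the exact system has no zero on its boundary and has Brouwer degree $\pm1$. By the continuation principle of Leray and Schauder \cite{LS}, there is a connected set $\mathcal C_k$ of zeros $({\bf w},\tau)$ which meets both $\tau=0$ and $\tau=1$. Moreover, ${\bf w}\to{\bf w}_*$ uniformly on $\mathcal C_k$.

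On $\mathcal C_k$, symmetry and \eqref{mult} show that $\fc_{j0}=\dots=\fc_{jn}=0$ for all $j\ge1$. Identity \eqref{KW} for $\widetilde K$ then gives
\begin{equation}\label{last}
(p+1)\,\cB_0(\cX)=\int_{\R^n}(\cX K)\,u^{p+1}.
\end{equation}

\medskip
\noindent\emph{Step 3. The last condition.}
Proposition \ref{count} applies on $\mathcal C_k$. It gives $\Phi(X_l)-\Phi(X_0)=b_l/\lambda+O(t^{1/5})$. Since $\Phi'(x_*)\ne0$ and $|X|^2=1-v^2$, we obtain
$$
|X-X_*|\ls\lambda^{-1}\asymp v^{1/J},\qquad \xi_l=\frac{b_l}\lambda+O(v^4).
$$
Recall that $b_1=1$, $b_2=\alpha$ and $Q(b)=0$. By \eqref{F} and the choice of $\kappa$,
$$
F_{1/\alpha}(X,v)=\Big((\kappa_*-\kappa)^2-\tfrac14\kappa^2+o(1)\Big)v^2\le-\tfrac15\kappa^2v^2 .
$$

We now use Proposition \ref{KWe} and \eqref{scales}. At $\tau=0$ all the $z_j$ are $O(t_0^{1/2})$. So Lemma \ref{poly} and \eqref{tail} give $\int(\cX\bar K)u^{p+1}\ls t_0^n=o(v^{B+2})$, and \eqref{last} is negative. At $\tau=1$ we have $\int(\cX\bar K)u^{p+1}\gtrsim z_0^{4n}=t_0^{n-1/3}$, while $v^B=o(t_0^{n-1/3})$. So \eqref{last} is positive.

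Hence $\cB_0(\cX)=0$ at some point of $\mathcal C_k$. The values at $a_0$ of $\cX$, of $\partial_v$ and of the rotations of $X$ span $\{Y=0\}$. By \eqref{mult}, $\fc=0$ at that point. Thus $u$ solves $(\mathcal N_{K_{1/\alpha}})$, and $\|u\|^2\gtrsim k$.
\end{pf}

\begin{pfn}{Theorem \ref{T2}}
Take $K_s$ as in \eqref{K}, with $\varepsilon$ and then $\eta$ rational and small enough. Parts i) and ii) follow from (D) and Propositions \ref{sound} and \ref{exist}. Suppose that the least value of $\|u\|$ were bounded by a computable function of $\alpha\in A$. By Proposition \ref{sound}, one could then decide whether $\alpha\in A$ by testing finitely many integer points. So $A$ would be recursive.
\end{pfn}

\section{Appendix}

\begin{pfn}{Lemma \ref{poly}}
Extend $f$ from a neighborhood of $\Sigma\cup\bigcup C_l$ to a smooth $G$-invariant function on the equator. Let $\omega:=\big((v^2+|Y|^2)\prod_lR_l\big)^B$. Let $\chi(z)$ be a cutoff function which equals $1$ for $|z|\le\frac14$ and $0$ for $|z|\ge\frac12$. For a small $\varsigma>0$ put
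$$
K^\flat:=\chi(z)\big(f(\theta)+z\,\omega(\theta)\big)+g(z)+g_1(z).
$$
Here $g_1$ is a smooth odd nondecreasing function which vanishes for $|z|\le\varsigma$ and equals a rational constant for $z\ge1-\varsigma$. We choose $g_1'$ large on $\frac14\le|z|\le\frac12$. Since $\cX=(1-z^2)\partial_z$ at fixed $\theta$, we then have
$$
\cX K^\flat\gtrsim\dist(\cdot,\cZ)^{2B}\quad\mbox{on }\Sn .
$$
Near $\Sigma$ and the circles, $K^\flat-f-g=O(\dist(\cdot,\cZ)^{2B})$. Near each pole, $K^\flat-g$ is a rational constant. (The expansion in Lemma \ref{poly} is understood up to this additive constant at the poles. Only derivatives of $K$ are used there.)

Let $L:=2B+1$. Near each component of $\cZ$, the function $K^\flat$ agrees to order $L$ with a rational polynomial. To see this on the equator, replace $(1-z^2)^{-1/2}$ by a Taylor polynomial in $\theta=\zeta(1-z^2)^{-1/2}$. The polynomial
$$
\Pi:=z+\tfrac{25}{16}\sum_l(l+2)|Y_l|^2
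$$
takes distinct integer values on the components of $\cZ$. Hermite interpolation in $\Pi$ therefore glues the local polynomials into one rational polynomial $K^\sharp$ with $K^\flat-K^\sharp=O(\dist(\cdot,\cZ)^L)$.

Each of $\Sigma$, the circles and the pair of poles is cut out transversally in $\Sn$ by rational affine equations. Taking products of these equations, and using Taylor's formula and a partition of unity, we can write
$$
K^\flat-K^\sharp=\sum_i\psi_i\,\pi_i .
$$
The sum is finite, the $\psi_i$ are smooth, and the $\pi_i$ are rational polynomials which vanish to order $L$ on $\cZ$.

Replace each $\psi_i$ by a rational polynomial which is close to it in $C^1$. This changes $\cX K^\flat$ by at most a small multiple of $\dist(\cdot,\cZ)^{2B}$. Finally, average the resulting polynomial over $G$. Averaging preserves both required properties. It also preserves rational coefficients, because the moments of the Haar measure of $G$ are rational.
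\end{pfn}

The last lemma is a version, adapted to \eqref{Fl}, of the analysis of isolated blow up points in \cite{L1,CL2}.

\begin{lem}\label{iso}
Let $u$ be a sequence of solutions of $(\mathcal N_K)$, written in stereographic charts, where $K$ satisfies \eqref{Fl} with $\beta=n-3$. Assume that $\n u(0)=0$, and that $u\ls|x|^{-\g}$ in $B(0,\varrho)$ with $\varrho\le1$. Then $u\ls u(0)$ in $B(0,\varrho/2)$.

Let $\delta$ be the bubble centred at $0$ with $\delta(0)=u(0)$. Let $t$ be its scale, and assume that $t=o(\varrho)$. Then $w:=K(0)^{\g/2}t^\g u(t\,\cdot)$ converges to $U$ in $C^2_{loc}$. The largest $\rho\le\varrho/4$ such that $u\le2\delta$ in $B(0,\rho)$ satisfies
\begin{gather*}
\rho\gtrsim\min\{\varrho,t^{1/(n-2)}\},\qquad t|\n K(0)|\ls(t/\rho)^{n-1}+t^{n-3},\\
\int_{|x|>\rho}|x|^{2-n}u^p\le Ct^{\g-1}+o(t^\g\varrho^{2-n}).
\end{gather*}
\end{lem}

\begin{pf}
Since $u^{p-1}\ls|x|^{-2}$, Harnack's inequality holds uniformly on dyadic annuli. As $u$ is superharmonic, its minimum on each sphere is at most $u(0)$. This proves the first assertion. The convergence $w\to U$ follows from \cite{CGS}. Hence $R:=\rho/t\to\infty$.

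Let $\hat K:=K(t\,\cdot)/K(0)$ and $V:=R^{n-2}w(R\,\cdot)$. By $w\le2U$ in $B(0,R)$ and Harnack's inequality, $V$ is locally bounded in $B(0,3)\setminus\{0\}$. Also $-\Delta V=O(R^{-2})V^p$. We split $w=\Gamma(\hat Kw^p)$ at $|y|=R$. Along a subsequence,
$$
V\to c_0|\cdot|^{2-n}+H\qquad\mbox{in }C^1_{loc}\big(B(0,2)\setminus\{0\}\big),
$$
where $H$ is harmonic in $B(0,2)$ and nonnegative in $B(0,1)$, and
\begin{equation}\label{H0}
H(0)=\lim R^{n-2}\,\Gamma\big(\hat Kw^p1_{|y|>R}\big)(0).
\end{equation}

We apply the Pohozaev identities on $B(0,R/2)$, together with \eqref{Fl}. The translations give
$$
|\n\hat K(0)|\ls R^{1-n}+t^{n-3},
$$
which is the second estimate. The dilation gives
$$
R^{2-n}\big(H(0)+o(1)\big)\ls\int_{B(0,R/2)}|y|\,|\n\hat K|\,w^{p+1}\ls R^{1-n}+t^{n-3}.
$$
If $\rho<\varrho/4$, then $w=2U$ at some point of $|y|=R$. So $H\not\equiv0$ and $H(0)>0$. In that case $R^{2-n}\ls t^{n-3}$, that is, $\rho^{n-2}\gtrsim t$. This proves the first estimate. In both cases the last estimate follows from \eqref{H0} and the dilation inequality.
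\end{pf}

\begin{thebibliography}{99}\small

\bibitem{Ad} A. Adler, \emph{Some recursively unsolvable problems in analysis}, Proc. Amer. Math. Soc. 22 (1969), 523--526.

\bibitem{ABE1} M. Ahmedou, M. Ben Ayed, K. El Mehdi, \emph{Nirenberg problem on high dimensional spheres: Blow up with residual mass phenomenon}, arXiv preprint, April 2024.

\bibitem{ABE2} M. Ahmedou, M. Ben Ayed, K. El Mehdi, \emph{On the Nirenberg problem on spheres: Arbitrarily many solutions in a perturbative setting}, arXiv:2407.18622.

\bibitem{B} A. Bahri, \emph{Critical points at infinity in some variational problems}, Pitman Res. Notes Math. 182, Longman, 1989.

\bibitem{BC} A. Bahri, J.-M. Coron, \emph{The scalar-curvature problem on the standard three-dimensional sphere}, J. Funct. Anal. 95 (1991), 106--172.

\bibitem{BCCH} M. Ben Ayed, Y. Chen, H. Chtioui, M. Hammami, \emph{On the prescribed scalar curvature problem on 4-manifolds}, Duke Math. J. 84 (1996), 633--677.

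\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CGY} S.-Y. A. Chang, M. Gursky, P. Yang, \emph{The scalar curvature equation on 2- and 3-spheres}, Calc. Var. 1 (1993), 205--229.

\bibitem{CY} S.-Y. A. Chang, P. Yang, \emph{A perturbation result in prescribing scalar curvature on $S^n$}, Duke Math. J. 64 (1991), 27--69.

\bibitem{CL1} C.-C. Chen, C.-S. Lin, \emph{Blowing up with infinite energy of conformal metrics on $S^n$}, Comm. Partial Differential Equations 24 (1999), 785--799.

\bibitem{CL2} C.-C. Chen, C.-S. Lin, \emph{Prescribing scalar curvature on $S^N$, Part 1: Apriori estimates}, J. Differential Geom. 57 (2001), 67--171.

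\bibitem{DL} J. Denef, L. Lipshitz, \emph{Power series solutions of algebraic differential equations}, Math. Ann. 267 (1984), 213--238.

\bibitem{HL} Z.-C. Han, Y. Y. Li, \emph{A note on the Kazdan--Warner type condition}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 283--292.

\bibitem{JP} W. Ji, Y. Pu, \emph{Finitely many solutions for the prescribed scalar curvature problem at the critical flatness order}, arXiv:2610.32707.

\bibitem{KW} J. Kazdan, F. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. 10 (1975), 113--134.

\bibitem{LS} J. Leray, J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.

\bibitem{L1} Y. Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations 120 (1995), 319--410.

\bibitem{L2} Y. Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part II: Existence and compactness}, Comm. Pure Appl. Math. 49 (1996), 541--597.

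\bibitem{LWX} Y. Y. Li, J. Wei, H. Xu, \emph{Multi-bump solutions of $-\Delta u=K(x)u^{(n+2)/(n-2)}$ on lattices in $\R^n$}, J. Reine Angew. Math. 743 (2018), 163--211.

\bibitem{MM1} A. Malchiodi, M. Mayer, \emph{Prescribing Morse scalar curvatures: blow-up analysis}, Int. Math. Res. Not. (2021), 12532--12612.

\bibitem{MM2} A. Malchiodi, M. Mayer, \emph{Prescribing Morse scalar curvatures: pinching and Morse theory}, Comm. Pure Appl. Math. 76 (2023), 406--450.

\bibitem{Ma} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{SZ} R. Schoen, D. Zhang, \emph{Prescribed scalar curvature on the $n$-sphere}, Calc. Var. 4 (1996), 1--25.

\bibitem{WY} J. Wei, S. Yan, \emph{Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$}, J. Funct. Anal. 258 (2010), 3048--3081.

\end{thebibliography}

\end{document}
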